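\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mquestion}{Motivating Question}

\newcommand{\spar}[1]{\medskip\refstepcounter{theorem}\noindent\textbf{\thetheorem.}\label{#1}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathbb V}
\newcommand{\UU}{\mathbb U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Sel}{\mathrm{Sel}}
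\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Finiteness of Galois sections of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grothendieck's section conjecture predicts that the \'etale fundamental group of a smooth projective curve of genus at least two over a number field has only finitely many conjugacy classes of Galois sections. We prove this prediction for every curve and every number field. Our main theorem is that Selmer sections are determined by their reductions at a finite set of places. By the recent proof of the $p$-adic section conjecture, every section is Selmer.

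The proof is an induction on the size of primes. It combines the recently established zero-free half-plane for Dedekind zeta functions with a new result over prime fields: the Frobenius traces of sheaves of bounded rank separate the points of the curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq2$ over a number field $k$. In his 1983 letter to Faltings, Grothendieck suggested that the rational points of $X$ can be read off from the exact sequence
\[
1\to\pi_1(X_{\bar k})\to\pi_1(X)\to G_k\to1 .
\]
Write $\Sec(X/k)$ for the set of its continuous splittings, or \emph{sections}, up to conjugation by $\pi_1(X_{\bar k})$. Every rational point gives a section, and the resulting map
\begin{equation}\label{eq:kummer}\tag{$\dagger$}
X(k)\to\Sec(X/k)
\end{equation}
is injective.

\begin{conjecture}[Grothendieck]
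The map \eqref{eq:kummer} is bijective.
\end{conjecture}

Since $X(k)$ is finite \cite{Faltings}, the conjecture predicts that $\Sec(X/k)$ is finite. A priori it is only a profinite set. Betts and Dan-Cohen \cite{BDC} ask whether it carries a Weil height, and whether such a height would yield its finiteness for some curves. They judge this to be inaccessible and turn to a motivic analogue of the section set, for which they prove a finiteness statement under the hypothesis of the Manin--Dem'janenko theorem. Here we return to the \'etale problem.

\begin{mquestion}
Is $\Sec(X/k)$ finite?
\end{mquestion}

We show that it always is. Call a section $s$ \emph{Selmer} if, for each finite place $v$ of $k$, its restriction to the decomposition group at $v$ comes from a point $x_v(s)\in X(k_v)$. This point is unique, and at a place of good reduction it has a reduction $\bar x_v(s)\in X(\FF_v)$. Let $\Sec^\Sel(X/k)$ be the set of Selmer sections.

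\begin{Theorem*}[See \ref{thm:main} below]
There is a finite set $T$ of places of good reduction for $X$ such that the map
\[
\Sec^\Sel(X/k)\to\prod_{v\in T}X(\FF_v),\qquad s\mapsto(\bar x_v(s))_{v\in T},
\]
is injective. In particular, $\Sec^\Sel(X/k)$ is finite.
\end{Theorem*}

\begin{Corollary*}[See \ref{cor:main} below]
The finite descent locus $X(\mathbb A_k)_\bullet^{\mathrm{f\text{-}cov}}$ and the section set $\Sec(X/k)$ are finite.
\end{Corollary*}

We rely on two results from preprints of 2026. The theorem uses the fact that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}s>31/32$. This is due to Cureton and Thorner \cite{CT}, building on \cite{OpenAIQRH}; see also \cite{Liu}. Any other constant less than $1$ would serve, and so would the generalised Riemann hypothesis. The passage from Selmer sections to all sections uses the $p$-adic section conjecture \cite{OpenAIsec}, which enters nowhere else. We do not use Faltings' finiteness theorems, so we also obtain a new proof of the Mordell conjecture.

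The strategy is to show that agreement of two Selmer sections $s,s'$ at small primes propagates to larger primes. Let $J$ be the Jacobian of $X$, let $K/k$ be a suitable finite extension, and put $K_m=K(J[m])$ for $m$ a power of $2$. Suppose that $s$ and $s'$ have the same reduction at all degree one primes of $K_m$ of norm at most $m^A$, where $A$ depends only on $g$. A lisse $2$-adic sheaf on $X_{K_m}$ gives two Galois representations, by pullback along $s$ and along $s'$. If its rank is bounded and it has good reduction outside a fixed set of primes, then Faltings' lemma and the effective Chebotarev theorem show that these representations have the same character. Their Frobenius traces therefore agree at \emph{all} good primes. We show that such traces determine the reduction of a section at every degree one prime of norm at most $m^{2A}$. This gives the original hypothesis with $2m$ in place of $m$, and the induction continues. Finally, sections which agree at all of these primes are conjugate.

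\subsection{Results over finite fields}
The main work is in the step from traces to points.

\begin{Theorem*}[See \ref{thm:sep} below]
For every $A\geq1$ there is an integer $n$ with the following property. Let $m$ be a sufficiently large power of $2$, and let $w$ be a place of $K_m$ with residue field $\FF_p$, where $p\leq m^A$ is prime. Then any two points of $X(\FF_p)$ are distinguished by the Frobenius traces of a lisse $\QQ_2(\mu_m)$-sheaf of rank at most $n$ on the integral model of $X_{K_m}$.
\end{Theorem*}

The rank $n$ does not depend on $m$ or $p$, and this is essential. The sheaves of rank one attached to $J[m]$ see only the class of a point modulo $mJ(\FF_p)$, which is very little when $A$ is large. We improve on this in three steps.

First, we twist the Atiyah--Kodaira family by characters of $J[m]$ and take tensor constructions. This yields $p$ distinct irreducible sheaves of bounded rank. By Deligne's theorem, their trace functions span a positive proportion of all functions on $X(\FF_p)$. A Kneser-type lemma then produces many subsets of bounded size, called \emph{cells}, whose indicator functions are combinations of traces.

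Second, by summing over cells we show that traces determine the power residue symbols of rational functions whose divisors are made of cells.

Third, these symbols are the values of rational functions of degree much less than $p$. A Wronskian argument shows that these functions span a large linear system, and Castelnuovo's genus bound then shows that they identify few pairs of points. So many single points are cells, and a second use of the symbols separates all points.

\subsection{Further discussion}
The closest earlier result is that of Betts and Stix \cite{BS}. Adapting the method of Lawrence and Venkatesh \cite{LV}, they show that the image of $\Sec^\Sel(X/k)$ in each $X(k_v)$ is finite when $k$ contains no CM subfield. Chabauty--Kim theory gives statements of the same kind \cite{BKL}, now unconditionally over $\QQ$ by work of Zehavi \cite{Zehavi}. These results control one local component at a time, and do not bound the number of sections with a given component. Finiteness of $\Sec(X/k)$ itself was known, as far as we are aware, only for curves where the full section conjecture is known. Examples are curves without sections, the modular curves $X_0(N)$ and $X_1(N)$ over $\QQ$ \cite{Stoll,OpenAIsec}, and Fermat curves over $\QQ$ \cite{Zhou}.

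Several of our tools have a history. The comparison of Galois representations at finitely many primes is from \cite{Faltings}, and effective Chebotarev bounds were applied to such questions in \cite{Serre}. The family of curves we use is that of Kodaira and Atiyah \cite{Atiyah}, which Parshin brought to bear on the Mordell conjecture. Twisting a family by many characters of an abelian variety is an idea of Lawrence and Sawin \cite{LS}. The third step above is in the tradition of Stepanov's method \cite{SV} and of Carlitz's theorem on permutations preserving quadratic residues \cite{Carlitz}. For comparisons of Selmer elements and Selmer sections through their behaviour on large sets of places, see Stoll \cite{Stoll} and Porowski \cite{Porowski}. Our last step follows Stoll's use of homotheties, but the places available to us form a much thinner set.

We do not prove that the finitely many sections come from rational points. Nor do we construct a height. Over a fixed field $k$, finiteness makes every extension of a Weil height to $\Sec(X/k)$ equivalent to every other, but the question of \cite{BDC} remains meaningful over $\bar k$.

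\subsection*{Structure and outline}
Sections \ref{sec:primes} and \ref{sec:linear} collect tools. In \S\ref{sec:traces} we define the spaces of trace functions and state the separation theorem. The three steps of its proof occupy \S\S\ref{sec:cells}, \ref{sec:symbols} and \ref{sec:sep}. The application to sections is in \S\ref{sec:sections}, which can be read directly after \S\ref{sec:traces}.

\subsection*{Notations and conventions}
We fix an embedding $\bar k\subset\CC$ and an isomorphism $\bar\QQ_2\cong\CC$. The letters $m$ and $R$ always denote powers of $2$, and $E_m=\QQ_2(\mu_m)$. The residue field of $E_m$ is $\FF_2$. A finite place $w$ of a number field has \emph{degree one} if its norm $Nw$ is prime. If $S$ is a set of primes, ``outside $S$'' means ``not above $S$''. For subspaces $V,W$ of an algebra, $VW$ is the span of the products of their elements.

\section{Preliminaries: Small primes and Faltings' lemma}\label{sec:primes}

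\begin{theorem}[{\cite[Theorem 1.1]{CT}}]\label{thm:qrh}
For every number field $L$, the function $\zeta_L(s)$ has no zero with $\operatorname{Re}s>31/32$.
\end{theorem}

The following consequence is standard \cite{LO,FSW}. We recall the proof of the weak form that we need.

\begin{proposition}\label{prop:cheb}
For every finite set $S$ of primes there is a constant $c_S$ with the following property. Let $L/F$ be a Galois extension of number fields with $L/\QQ$ unramified outside $S$. Then every conjugacy class of $\Gal(L/F)$ is the Frobenius class of a degree one place $w$ of $F$, outside $S$, with $Nw\leq c_S[L:\QQ]^{64}$.
\end{proposition}

\begin{proof}
Let $d$ and $D$ be the degree and absolute discriminant of $L$. Hensel's bound on the different gives $\log D\leq d\sum_{p\in S}\log(pd)$, so $d+\log D\ll_S d^2$. Let $\sigma\in\Gal(L/F)$ have fixed field $F'$. Then $\zeta_L(s)=\prod_\eta L(s,\eta)$, where $\eta$ runs over the characters of $\langle\sigma\rangle$, viewed as Hecke characters of $F'$. By Theorem \ref{thm:qrh}, the zeros of each factor have real part at most $31/32$.

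Fix a smooth function $\phi\geq0$ with support in $[1/2,1]$ and integral $1$. The explicit formula and the usual count of zeros \cite[Theorem 5.11 and Proposition 5.7]{IK} give
\[
\sum_\eta\bar\eta(\sigma)\sum_{\mathfrak a\subset\cO_{F'}}\eta(\mathfrak a)\Lambda(\mathfrak a)\phi(N\mathfrak a/x)=x+O\bigl(x^{31/32}(d+\log D)\bigr).
\]
Ideals whose norm is not prime contribute $O(dx^{1/2}\log x)$. Take $x=c_Sd^{64}$ with $c_S$ large. Then some ideal of prime norm in $[x/2,x]$ contributes to the left side. It lies outside $S$, so its Frobenius is $\sigma$. Let $w$ be the place of $F$ below it.
\end{proof}

\begin{lemma}[Faltings]\label{lem:faltings}
Let $F/\QQ$ be a number field unramified outside $S$, and let $\rho,\rho'\colon G_F\to\GL_n(E_m)$ be continuous and unramified outside $S$. Suppose that their Frobenius traces agree at all degree one places $w$ outside $S$ with $Nw\leq c_S(2^{2n^2}[F:\QQ])^{64}$. Then $\tr\rho=\tr\rho'$.
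\end{lemma}

\begin{proof}
Let $\cO$ be the ring of integers of $E_m$ and $\mathfrak p$ its maximal ideal. The $\cO$-span $M$ of the image of $\rho\oplus\rho'$ is an $\cO$-algebra, free of rank at most $2n^2$. So $G_F\to(M/\mathfrak pM)^\times$ cuts out an extension of degree at most $2^{2n^2}$. By Proposition \ref{prop:cheb}, the Frobenius elements at the given places and their conjugates cover its Galois group. They therefore span $M/\mathfrak pM$, and by Nakayama's lemma they span $M$. The linear form $\tr\rho-\tr\rho'$ on $M$ vanishes on them.
\end{proof}

\section{Preliminaries: Spaces of functions and linear systems}\label{sec:linear}

The first lemma is a form of Kneser's theorem for algebras; compare \cite{MZ}.

\begin{lemma}\label{lem:kneser}
Let $P$ be a finite set, and let $V\subset\CC^P$ be a subspace with $1\in V$ and $\dim V\geq c|P|$, where $c>0$. Then there are at least $c|P|/4$ disjoint nonempty subsets of $P$, each of size at most $4/c$, whose indicator functions lie in $V^{\lceil2/c\rceil+1}$.
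\end{lemma}

\begin{proof}
There is an $i$ with $1\leq i\leq\lceil2/c\rceil$ and $\dim V^{i+1}-\dim V^i\leq c|P|/2$. Consider pairs of subspaces $(V',W')$, both containing $1$, with
\[
V'W'\subset V^{i+1},\qquad\dim V'+\dim W'=\dim V+\dim V^i .
\]
One such pair is $(V,V^i)$. Choose one with $\dim V'$ minimal. If $u\in W'$ is a unit, then $(V'\cap u^{-1}W',\,W'+uV')$ is again such a pair, so $uV'\subset W'$. As $W'$ is spanned by units, $V'W'\subset W'$. Hence the algebra $H$ generated by $V'$ lies in $W'\subset V^{i+1}$, and
\[
\dim H\geq\dim V'\geq\dim V+\dim V^i-\dim V^{i+1}\geq c|P|/2 .
\]
Now $H$ consists of the functions constant on the blocks of a partition of $P$. There are at least $c|P|/2$ blocks, and at most $c|P|/4$ of them have size greater than $4/c$.
\end{proof}

In the next two lemmas, $Z$ is a smooth projective curve of genus $g$ over $\bar\FF_p$, $\mathcal L$ is a line bundle on $Z$ of degree $d<p$, and $W\subset H^0(Z,\mathcal L)$ is a subspace of dimension $r$.

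\begin{lemma}\label{lem:wronskian}
Let $N\geq2r$. Suppose that there are $M$ points of $Z$ at each of which some $r'$-dimensional subspace of $W$ vanishes to order at least $N$. Then $Mr'N\leq2r(d+gr)$.
\end{lemma}

\begin{proof}
Let $j_0(u)<\dots<j_{r-1}(u)$ be the vanishing orders of $W$ at $u$. Since $d<p$, the Wronskian of $W$ is nonzero, and
\[
\sum_u\sum_i\bigl(j_i(u)-i\bigr)\leq rd+r(r-1)(g-1)
\]
by \cite[Theorem 1.5 and Corollary 1.8]{SV}. All terms are nonnegative, and each of the given points contributes at least $r'(N-r)\geq r'N/2$.
\end{proof}

\begin{lemma}\label{lem:castelnuovo}
Suppose that $r\geq4$. Let $\varphi\colon Z\to\PP^{r-1}$ be the morphism defined by $W$, let $\nu\colon Z\to Z'$ be the induced map to the normalisation of its image, and put $b=\deg\nu$. Then $b\leq d/(r-1)$. Moreover, there are at most $bd^2/(r-2)$ points $t\in Z$ for which some $t'$ satisfies $\varphi(t)=\varphi(t')$ and $\nu(t)\neq\nu(t')$.
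\end{lemma}

\begin{proof}
The image is an integral nondegenerate curve, of degree between $r-1$ and $d/b$. By Castelnuovo's bound, its arithmetic genus $p_a$ is at most $d^2/(2(r-2))$. (See \cite[Chapter 3]{Harris}, and \cite{Rathmann} for positive characteristic; a curve of degree less than $p$ is not strange.) A point with $\mu\geq2$ branches contributes at least $\mu-1\geq\mu/2$ to $p_a$. So at most $2p_a$ points of $Z'$ lie over such points.
\end{proof}

\section{Trace functions}\label{sec:traces}

\spar{par:family}
\textbf{The Atiyah--Kodaira family.}
Choose an open subsurface $\Pi\subset X(\CC)$ and a homeomorphism $\Pi\cong\CC\smallsetminus\{0,1\}$, such that the classes $a_0,a_1$ of the loops around $0$ and $1$ form part of a basis of $H_1(X(\CC),\ZZ)$. This is possible because $g\geq2$: thicken two disjoint curves of a symplectic basis, together with an arc joining them.

Choose a connected \'etale double cover $Y\to X_{\bar k}$ which splits over $\Pi$, and let $\iota$ be its involution. Let $\beta\colon B\to Y$ be the \'etale cover with group $H_1(Y,\ZZ/2)$. The graphs of $\beta$ and $\iota\beta$ are disjoint curves in $B\times Y$. Their sum has class zero in $H^2(B\times Y,\ZZ/2)$, because the two graphs have the same degrees over the factors and $\beta^*$ vanishes on $H^1(Y,\ZZ/2)$. So there is a double cover $\cC\to B\times Y$ branched exactly along the two graphs \cite{Atiyah}. Let
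\[
\pi_B,\ \pi_Y\colon\cC\to X_{\bar k}
\]
be the composites through $B$ and through $Y$. The map $\pi_B$ is smooth and proper of relative dimension one.

\spar{par:fields}
\textbf{Fields and models.}
Fix a finite extension $K/k$ over which $\cC$, $\pi_B$, $\pi_Y$ and a point $o\in X$ are defined. Fix a finite set $S$ of primes, containing $2$ and the primes ramified in $K$, such that $X$ has a smooth proper model $\cX$ over $\cO_k[1/S]$ and the above data extend over $\cO_K[1/S]$, with $\pi_B$ smooth and proper.

Put $K_m=K(J[m])$. This field contains $\mu_m$, is unramified outside $S$, and has $[K_m:K]\leq m^{4g^2}$. Let $\cX_m$ be the base change of $\cX$ to $\cO_{K_m}[1/S]$. Pulling back multiplication by $m$ along $t\mapsto[t-o]$ gives a Galois cover of $\cX_m$ with group $J[m]$. So each character $\chi$ of $J[m]=H_1(X(\CC),\ZZ/m)$ gives a lisse $E_m$-sheaf $\LL_\chi$ of rank one on $\cX_m$.

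\begin{definition}\label{def:V}
Let $w$ be a degree one place of $K_m$ outside $S$, with residue field $\FF_p$, and put $P=\cX_m(\FF_w)$. We write $V_n\subset\CC^P$ for the span of the Frobenius trace functions of all lisse $E_m$-sheaves of rank at most $n$ on $\cX_m$. For $t,t'\in P$, we write $t\sim_nt'$ if every function in $V_n$ takes the same value at $t$ and $t'$.
\end{definition}

We write $X_w$ and $J_w$ for the reductions at $w$. Note that $p\equiv1\bmod m$, that $1\in V_1$, and that $V_nV_{n'}\subset V_{nn'}$. The trace functions of the $\LL_\chi$ are the characters of $J_w(\FF_p)/m$, composed with
\[
\psi\colon P\to J_w(\FF_p)/m,\qquad t\mapsto[t-o].
\]
Hence the indicator function of every fibre of $\psi$ lies in $V_1$.

\begin{theorem}[Separation]\label{thm:sep}
For every $A\geq1$ there are integers $n$ and $m_0$ with the following property. If $m\geq m_0$ and $w$ is a degree one place of $K_m$ outside $S$ with $Nw\leq m^A$, then $V_n$ separates the points of $P$.
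\end{theorem}

The proof takes up \S\S\ref{sec:cells}--\ref{sec:sep}. In those sections $A$ is fixed and $p=Nw\leq m^A$. Constants, including those implied by $\ll$ and by the word ``bounded'', are independent of $m$ and $w$. We always take $m$, and hence $p>m$, to be large in terms of the constants already chosen. In particular, $p/2\leq|P|\leq2p$ and $|J_w(\FF_p)|\leq2p^g$.

We will need to sum over auxiliary points. Let $\Conf_i\subset\cX_m^i$ be the scheme of $i$-tuples of distinct points.

\begin{lemma}\label{lem:sums}
Let $\mathbb G$ be a lisse $E_m$-sheaf of rank at most $n$ on $\Conf_{1+h}$. Then the function
\[
t\mapsto\sum_{(t,u_1,\dots,u_h)\in\Conf_{1+h}(\FF_w)}\tr\bigl(\mathrm{Frob}_{(t,u_1,\dots,u_h)}\mid\mathbb G\bigr)
\]
lies in $V_{n'}$, where $n'$ depends only on $g$, $h$ and $n$.
\end{lemma}

\begin{proof}
The projection $\pi\colon\Conf_{i+1}\to\Conf_i$ is the complement of $i$ disjoint sections in a smooth proper relative curve. Its base is regular with generic point of characteristic zero, so a lisse sheaf of rank $n$ is tame along these sections. Its direct images $R^a\pi_!$ are then lisse \cite[4.7.1]{Katz}, of rank at most $(2g+i)n$. Apply the Grothendieck--Lefschetz trace formula $h$ times.
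\end{proof}

\section{Many irreducible sheaves, and small cells}\label{sec:cells}

\begin{proposition}\label{prop:dim}
There are constants $n$ and $c>0$ such that $\dim V_n\geq c|P|$.
\end{proposition}

Paragraphs \ref{par:V}--\ref{par:gram} contain the proof.

\spar{par:V}
Let $m\geq16$. For each primitive $m$th root of unity $\zeta$, choose a character $\chi$ of $J[m]$ with $\chi(a_0)=\zeta$ and with $\chi(a_1)$ of order $8$. Put
\[
\VV_\zeta=R^1\pi_{B*}\,\pi_Y^*\LL_\chi .
\]
This is a lisse $E_m$-sheaf on $\cX_m$, of rank at most that of $R^1\pi_{B*}E_m$. It is a direct summand of the cohomology of a smooth proper family of curves. So it is pure of weight one and geometrically semisimple \cite{Deligne}.

\spar{par:hyper}
\textbf{A hypergeometric summand.}
Let $\Pi'\subset Y(\CC)$ be one of the two lifts of $\Pi$, and let $B'$ be a connected component of $\beta^{-1}(\Pi')$. Thus $B'\to\Pi$ is a finite covering. Choose a positive even integer $e$ such that the $e$th power $\gamma$ of the loop around $0$ lies in $\pi_1(B')$. Both $e$ and $\gamma$ are independent of $m$ and $\zeta$.

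We claim that the restriction of $\VV_\zeta$ to $\pi_1(B')$ has a direct summand of rank two, whose projective monodromy is Zariski dense in $\mathrm{PGL}_2$, and on which the two eigenvalues of $\gamma$ have ratio $\zeta^{\pm e}$.

Let $\epsilon$ be the sign local system of the double cover $\cC\to B\times Y$. For $z\in B'$ with image $t\in\Pi'$, the anti-invariant part of $H^1(\cC_z,\LL_\chi)$ is $H^1(Y\smallsetminus\{t,\iota t\},\epsilon_z\otimes\LL_\chi)$. These groups form a summand of $\VV_\zeta|_{B'}$. The point $\iota t$ is not in $\Pi'$. On $\Pi'\smallsetminus\{t\}\cong\CC\smallsetminus\{0,1,t\}$, the monodromies of $\epsilon_z\otimes\LL_\chi$ around $0$, $1$, $t$ and $\infty$ are
\[
\alpha_0=\pm\zeta,\qquad\alpha_1=\pm\chi(a_1),\qquad-1,\qquad(-\alpha_0\alpha_1)^{-1},
\]
with signs independent of $z$. None of these equals $1$. Hence the composite
\[
H^1_c(\Pi'\smallsetminus\{t\})\to H^1(Y\smallsetminus\{t,\iota t\})\to H^1(\Pi'\smallsetminus\{t\}),
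\]
with coefficients in $\epsilon_z\otimes\LL_\chi$, is an isomorphism. So the groups $H^1(\Pi'\smallsetminus\{t\})$ form a direct summand of $\VV_\zeta|_{B'}$.

Up to duality and a twist of rank one, this summand is the pullback to $B'$ of the local system of the Euler integrals
\[
\int u^{\lambda_0}(u-1)^{\lambda_1}(u-t)^{1/2}\,du,\qquad\exp(2\pi i\lambda_j)=\alpha_j ,
\]
that is, of a Gauss hypergeometric equation. We use two classical facts about it \cite{DM,BH}. It is irreducible, since none of the four monodromies is $1$. Its local monodromies at $t=0$ and $t=1$ have eigenvalue ratios $-\alpha_0$ and $-\alpha_1$, up to inversion.

The projective monodromy group is thus irreducible, and generated by two elements of orders $m$ and $8$. It is not contained in the normaliser of a torus, where all elements outside the torus have order $2$. It is not $A_4$, $S_4$ or $A_5$, whose elements have order at most $5$. So it is Zariski dense in $\mathrm{PGL}_2$, and so are its subgroups of finite index. This proves the claim.

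\spar{par:U}
\textbf{Irreducible sheaves.}
Put $r=\lfloor A\rfloor+1$, and let $\boldsymbol\zeta=(\zeta_1,\dots,\zeta_r)$ be a tuple of primitive $m$th roots of unity. Let $\fg$ be the derived algebra of the Lie algebra of the geometric monodromy group of $\VV=\bigoplus_i\VV_{\zeta_i}$. It is semisimple and defined over $E_m$. The geometric monodromy group is normalised by $\pi_1(\cX_m)$, so $\fg$ is a lisse subsheaf of $\End\VV$. In particular it is pure of weight zero.

Let $\mathfrak h$ be the Lie algebra of the Zariski closure of $\pi_1(B')$ in $\GL(\VV)$. By \ref{par:hyper}, for each $i$ the subalgebra $[\mathfrak h,\mathfrak h]\subset\fg$ has a $\gamma$-equivariant quotient $\mathfrak{pgl}_2$ on which $\gamma$ has eigenvalues $1$ and $\zeta_i^{\pm e}$. So every $\zeta_i^e$ is an eigenvalue of $\gamma$ on $\fg$.

Let $\fg_1,\dots,\fg_a$ be the simple ideals of $\fg\otimes\bar\QQ_2$, and consider their product
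\[
\fg_1\fg_2\cdots\fg_a\subset\Sym^a\fg\otimes\bar\QQ_2 .
\]
This subspace is stable under $\Gal(\bar\QQ_2/E_m)$ and under all automorphisms of $\fg$. It therefore defines a lisse $E_m$-sheaf $\UU_{\boldsymbol\zeta}$ on $\cX_m$, which is pure of weight zero and has rank at most a constant $n$. As a representation of $\fg$ it is the tensor product of the adjoint representations of the $\fg_i$. Hence it is absolutely irreducible and faithful.

It follows that $\UU_{\boldsymbol\zeta}$ is geometrically irreducible, and that $\fg$ embeds equivariantly in $\End\UU_{\boldsymbol\zeta}$. So each $\zeta_i^e$ is one of the at most $n^2$ eigenvalues of $\gamma$ on $\End\UU_{\boldsymbol\zeta}$. A given geometric isomorphism class thus arises from at most $(en^2)^r$ tuples, and we obtain at least $(m/(2en^2))^r$ classes. For large $m$ this number exceeds $m^A\geq p$.

\spar{par:gram}
Choose $p$ geometrically non-isomorphic sheaves among the $\UU_{\boldsymbol\zeta}$. The specialisation map $\pi_1(X_{\bar k})\to\pi_1(X_{w,\bar\FF_p})$ is surjective, so they remain geometrically irreducible and non-isomorphic on $X_w$. Let $F_1,\dots,F_p\in V_n$ be their trace functions. By the trace formula and Deligne's theorem \cite{Deligne}, their Gram matrix $G$ has entries
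\[
G_{ij}=\sum_{t\in P}F_i(t)\overline{F_j(t)}=p\,\delta_{ij}+O(\sqrt p).
\]
Therefore $\tr G\gg p^2$ and $\tr G^2\ll p^3$. By the Cauchy--Schwarz inequality, $G$ has rank at least $(\tr G)^2/\tr G^2\gg p$. This proves Proposition \ref{prop:dim}.\qed

\begin{definition}
A \emph{system of cells of type $(c,C,n)$} is a collection of at least $cp$ disjoint nonempty subsets of $P$, called \emph{cells}. Each cell is required to have at most $C$ elements, to lie in a fibre of $\psi$, and to have its indicator function in $V_n$. We identify a cell with the reduced divisor that it supports.
\end{definition}

\begin{corollary}\label{cor:cells}
There is a system of cells whose type is independent of $m$ and $w$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:kneser} to the space $V_n$ of Proposition \ref{prop:dim}, and intersect the resulting sets with the fibres of $\psi$.
\end{proof}

\section{Power residue symbols}\label{sec:symbols}

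\begin{proposition}\label{prop:symbol}
Fix a type $(c,C,n)$, a power $R$ of $2$ and an integer $j$. There is a constant $n'\geq n$ such that the following holds, for large $m$, for every system of cells of this type. Let $f\in\FF_p(X_w)^\times$ be a function whose divisor is an integer combination of at most $j$ cells. If $t,t'\in P$ lie outside these cells and $t\sim_{n'}t'$, then
\[
f(t)^{(p-1)/R}=f(t')^{(p-1)/R}.
\]
\end{proposition}

The proof is given in paragraphs \ref{par:sheaf}--\ref{par:sum}. We assume that $R\mid m$, so that $J_w[R]$ and $\mu_R$ are rational over $\FF_p$. For a function $f$ and a divisor $D=\sum n_uu$ disjoint from $\dv f$, we write $f(D)=\prod f(u)^{n_u}$, the product being over geometric points.

\spar{par:sheaf}
\textbf{A sheaf which computes the symbol.}
Let $\mathcal D_1$ and $\mathcal D_2$ be integer combinations of two disjoint sets of tautological sections of $\cX_m\times\Conf_i\to\Conf_i$. Assume that $R\mid\deg\mathcal D_1$ and $\deg\mathcal D_2=0$. We construct a lisse $E_m$-sheaf $\mathbb G$ of rank $R^{2g}$ on $\Conf_i$ with the following property. Suppose that at an $\FF_w$-point these divisors specialise to $D_1$ and $D_2$, with $[D_1]\in R\Pic(X_w)$ and $D_2=\dv f$. Then the trace of Frobenius on $\mathbb G$ at this point is
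\begin{equation}\label{eq:symbol}
R^{2g}\,\eta\bigl(f(D_1)\bigr),
\end{equation}
where $\eta$ is a character of $\FF_p^\times$ of exact order $R$, independent of the point.

Let $Z\to\Conf_i$ be the finite \'etale cover of degree $R^{2g}$ which parametrises $R$th roots of $[\mathcal D_2]$ in the Jacobian. The Poincar\'e bundle gives a line bundle $\mathcal M$ on $\cX_m\times Z$ and an isomorphism $\cO(\mathcal D_2)\cong\mathcal M^R\otimes\mathcal N$, with $\mathcal N$ pulled back from $Z$. Write $\mathcal M|_{\mathcal D_1}$ for the tensor product of the restrictions of $\mathcal M$ to the sections in $\mathcal D_1$, with their multiplicities. The $R$th power of the line bundle
\[
\mathcal M|_{\mathcal D_1}\otimes\mathcal N^{(\deg\mathcal D_1)/R}
\]
on $Z$ is $\cO(\mathcal D_2)|_{\mathcal D_1}$. The latter is trivialised by the canonical rational section of $\cO(\mathcal D_2)$. We thus get a $\mu_R$-torsor on $Z$. A faithful character of $\mu_R$ turns it into a sheaf of rank one, and we let $\mathbb G$ be the direct image of this sheaf.

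Above a point as described, $Z$ has $R^{2g}$ rational points. At any one of them, write $\mathcal M=\cO(D')$ with $D'$ disjoint from $D_1$, and $RD'=\dv f'$. The torsor at this point is the Kummer torsor of $(f/f')(D_1)$, up to an inversion which does not depend on the point. Now write $D_1=RD''+\dv f''$ with $D''$ disjoint from $D'$. By Weil reciprocity,
\[
f'(D_1)=f'(D'')^R\,f''(D')^R
\]
is an $R$th power. So all $R^{2g}$ points contribute $\eta(f(D_1))$, which proves \eqref{eq:symbol}.

\spar{par:ref}
\textbf{A reference divisor.}
Put $e=C!\cdot\lfloor4/c\rfloor!$. This number does not depend on $R$. Let $f$, $t$ and $t'$ be as in the proposition. Discard the $j$ given cells and any cells containing $t$ or $t'$. At least $cp/2$ cells remain.

The group $\Pic(X_w)/R$ has order $R^{2g+1}$. By Weil's bound for the covers of $X_w$ with group $J[R]$, each of its classes contains at most $2p/R^{2g}$ points of $P$. So the points of the remaining cells represent at least $cR^{2g}/4$ classes, all of degree one. These classes therefore generate a subgroup of index at most $4/c$.

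All points of a cell $E$ have the same class, so the class of $E$ is $|E|$ times the class of any of its points. It follows that there is an integer combination $D_0$ of at most $R^{2g}$ remaining cells such that
\[
[et-D_0]\in R\Pic(X_w).
\]
Since $t\sim_1t'$, we have $\psi(t)=\psi(t')$. So the same relation holds with $t'$ in place of $t$.

\spar{par:sum}
\textbf{Summing over the cells.}
Let $E_1,\dots,E_a$ be the cells used to express $\dv f$ and $D_0$, so that $a\leq j+R^{2g}$. Put $h=\sum|E_i|$. Name the coordinates on $\Conf_{1+h}$ as $x$ and $u_{i,l}$, where $1\leq l\leq|E_i|$. Replacing $t$ by $x$ and each $E_i$ by $\sum_lu_{i,l}$ in the divisors $et-D_0$ and $\dv f$ gives divisors $\mathcal D_1$ and $\mathcal D_2$ as in \ref{par:sheaf}. Let $\mathbb G$ be the resulting sheaf, and put
\[
\Phi(x)=\sum_{(x,u)\in\Conf_{1+h}(\FF_w)}\tr\bigl(\mathrm{Frob}_{(x,u)}\mid\mathbb G\bigr)\prod_{i,l}1_{E_i}(u_{i,l}).
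\]
The summand is a linear combination of trace functions of sheaves of rank at most $R^{2g}n^h$ on $\Conf_{1+h}$. By Lemma \ref{lem:sums}, $\Phi\in V_{n'}$ for a constant $n'\geq n$.

For $x\in\{t,t'\}$, the tuples $u$ which contribute are exactly the orderings of the cells $E_i$. By \eqref{eq:symbol},
\[
\Phi(x)=R^{2g}\prod_i|E_i|!\cdot\eta\bigl(f(ex-D_0)\bigr).
\]
So $t\sim_{n'}t'$ implies that $(f(t)/f(t'))^e$ is an $R$th power in $\FF_p^\times$. Finally, apply this with $R$ replaced by its product with the $2$-part of $e$. Then $f(t)/f(t')$ is itself an $R$th power, for the original $R$. This proves Proposition \ref{prop:symbol}.\qed

\section{Separation of points}\label{sec:sep}

\begin{proposition}\label{prop:single}
There is a system of cells, of type independent of $m$ and $w$, in which every cell is a single point.
\end{proposition}

We prove this in paragraphs \ref{par:system}--\ref{par:single}. Start with a system of cells of type $(c,C,n)$ as in Corollary \ref{cor:cells}. Put $j=3g$, fix a power $R$ of $2$ with
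\[
R>\max\bigl(2jC,\ 200j^3C^3/c\bigr),
\]
and put $N=(p-1)/R$. Let $n'$ be given by Proposition \ref{prop:symbol} for this $R$ and for divisors made of $2j$ cells.

\spar{par:system}
\textbf{A large linear system.}
At least $cp/C$ cells have the same size. The sums of $j$ distinct cells of this size give $\gg p^j$ divisors of the same degree, and these fall into at most $2p^g$ linear equivalence classes. Choose a family $\mathcal D$ of $\gg p^{2g}$ of them in a single class. If $M$ is the number of points in the union of their supports, then $M^j\geq|\mathcal D|$. Hence $M\gg p^{2/3}$.

Fix $D_0\in\mathcal D$. For $D\in\mathcal D$ choose $f_D\in\FF_p(X_w)^\times$ with $\dv f_D=D-D_0$. Working over $\bar\FF_p$, let
\[
W_1\subset H^0(\cO(ND_0))
\]
be the span of the functions $f_D^N$, and put $W=W_1^2\subset H^0(\cO(2ND_0))$. Then $1\in W_1\subset W$, and the degree $d$ of $2ND_0$ satisfies $d\leq2jCN<p$. We claim that
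\begin{equation}\label{eq:large}
\dim W>N/2 .
\end{equation}
Suppose not. As a section of $\cO(ND_0)$, the function $f_D^N$ vanishes to order $N$ at each point of $D$. So Lemma \ref{lem:wronskian}, applied to $W_1$ with $r'=1$, gives $\dim W_1\gg M$. The subspace $f_D^NW_1\subset W$ also vanishes to order at least $N$ at each point of $D$. A second application of the lemma gives
\[
\dim W\gg M\dim W_1\gg p^{4/3}.
\]
This contradicts $\dim W\leq N/2$.

\spar{par:partners}
\textbf{Few points have a partner.}
Say that $t\in P$ \emph{has a partner} if $t\sim_{n'}t'$ for some $t'\neq t$. We show that at most $cp/2$ points have a partner.

At most $jC$ points lie in $D_0$. Suppose that $t\notin D_0$ has a partner $t'$. The indicator functions of the cells lie in $V_{n'}$, so $t$ and $t'$ belong to the same cells. In particular $t'\notin D_0$. For $D\in\mathcal D$, either both points lie in $D$ and $f_D$ vanishes at both, or neither does and Proposition \ref{prop:symbol} applies. In both cases $f_D(t)^N=f_D(t')^N$. So every function in $W$ takes the same value at $t$ and $t'$.

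As $1\in W$, this gives $\varphi(t)=\varphi(t')$, in the notation of Lemma \ref{lem:castelnuovo}. By that lemma and \eqref{eq:large}, we have $b=\deg\nu\leq5jC$. The number of $t$ with a partner $t'$ such that $\nu(t)\neq\nu(t')$ is at most
\[
\frac{5jC\,(2jCN)^2}{N/2-2}\leq80j^3C^3N\leq\frac25\,cp .
\]

It remains to count the pairs of partners with $\nu(t)=\nu(t')$. Let $F$ be the Frobenius endomorphism of $J_w$. Since $F-1$ kills $J_w[m]$, we can write $F-1=m\theta$ for an isogeny $\theta$. This isogeny kills $mJ_w(\FF_p)$. Partners satisfy $\psi(t)=\psi(t')$, and therefore $\theta([t-t'])=0$.

The pair $(t,t')$ lies on an irreducible component of the fibre product of $\nu$ with itself, other than the diagonal. There are at most $b$ such components. Let $Z$ be the normalisation of one of them. Its two projections to $X_w$ have degree at most $b$. The map $\delta\colon Z\to J_w$ given by $(t,t')\mapsto[t-t']$ is not constant, because the difference map of a curve of genus at least two contracts only the diagonal.

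Let $\Theta$ be the theta divisor. The function $u\mapsto\deg u^*\Theta$ on morphisms $Z\to J_w$ is nonnegative and satisfies the parallelogram law, and composition with $F$ multiplies it by $p$. Hence $\deg\delta^*\Theta\leq4gb$, and
\[
m^2\deg(\theta\delta)^*\Theta=\deg(F\delta-\delta)^*\Theta\leq2(p+1)\cdot4gb .
\]
Since $3\Theta$ is very ample, the nonconstant map $\theta\delta$ sends at most $3\deg(\theta\delta)^*\Theta$ points to the origin. So there are $O(p/m^2)$ pairs of this kind. For large $m$, the total number of points with a partner is at most $cp/2$.

\spar{par:single}
At least $cp/2$ points therefore lie in a cell and have no partner. Let $t$ be such a point, and let $E$ be its cell. For each $t'\in E\smallsetminus\{t\}$ there is a function in $V_{n'}$ equal to $1$ at $t$ and to $0$ at $t'$. The product of these functions with $1_E$ is the indicator function of $t$, and it lies in $V_{n(n')^C}$. This proves Proposition \ref{prop:single}.\qed

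\begin{proof}[Proof of Theorem \ref{thm:sep}]
Take a system of cells as in Proposition \ref{prop:single}, and let $\Sigma\subset P$ be its union. Put $j=2g+1$, and let $x\neq x'$ be points of $P$. There are $\gg p^j$ reduced divisors of degree $j$ supported on $\Sigma\smallsetminus\{x,x'\}$. So at least $c'p^{j-g}$ of them are linearly equivalent to one of them, $D_0$. Here $c'>0$ is a constant, independent also of $x$ and $x'$.

Fix a power $R$ of $2$ with $R>1/c'$. Let $n$ be the constant $n'$ of Proposition \ref{prop:symbol} for this system of cells, for this $R$, and for $2j$ cells. Suppose that $x\sim_nx'$. Each divisor in our family has the form $D_0+\dv f$ for a unique $f\in H^0(\cO(D_0))$ with $f(x')=1$. By Proposition \ref{prop:symbol}, $f(x)$ is an $R$th power in $\FF_p^\times$.

But $H^0(\cO(D_0))$ has dimension $j-g+1$, and $D_0$ is very ample, so evaluation at $x$ and evaluation at $x'$ are independent linear forms. The number of such $f$ is therefore at most
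\[
\frac{p-1}R\,p^{j-g-1}<c'p^{j-g}.
\]
This is a contradiction.
\end{proof}

\section{Finiteness of sections}\label{sec:sections}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a number field $k$. There is a finite set $T$ of places of good reduction for $X$ such that the reduction map $\Sec^\Sel(X/k)\to\prod_{v\in T}X(\FF_v)$ is injective.
\end{theorem}

Keep the notation of \ref{par:fields}, and put $A=256g^2+1$. Let $\mathcal P_m$ be the finite set of degree one places $w$ of $K_m$ outside $S$ with $Nw\leq m^A$. We say that two Selmer sections $s,s'$ \emph{agree at level $m$} if $\bar x_v(s)=\bar x_v(s')$ for every place $v$ of $k$ below a place in $\mathcal P_m$.

The theorem follows from the next two propositions, by taking $T$ to be the set of places below $\mathcal P_{m_1}$.

\begin{proposition}\label{prop:induct}
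There is an $m_1$ such that, for $m\geq m_1$, any two Selmer sections which agree at level $m$ also agree at level $2m$.
\end{proposition}

\begin{proof}
Let $n$ and $m_0$ be given by Theorem \ref{thm:sep} for the exponent $2A$. Since $[K_m:K]\leq m^{4g^2}$ and $A>64\cdot4g^2$, we can choose $m_1\geq\max(m_0,2)$ such that
\[
c_S\bigl(2^{2n^2}[K_m:\QQ]\bigr)^{64}\leq m^A\qquad\text{for all }m\geq m_1 .
\]
Suppose that $s$ and $s'$ agree at level $m\geq m_1$. Let $\mathbb G$ be a lisse $E_m$-sheaf of rank at most $n$ on $\cX_m$. Pulling it back along $s$ and $s'$ gives representations $\rho$ and $\rho'$ of $G_{K_m}$.

Let $w$ be a place of $K_m$ outside $S$, lying above the place $v$ of $k$. The point $x_v(s)$ extends to an $\cO_v$-point of $\cX$. So $\rho$ is unramified at $w$, and its Frobenius trace there is the trace of $\mathbb G$ at $\bar x_v(s)\in\cX_m(\FF_w)$. The same holds for $s'$. The traces of $\rho$ and $\rho'$ thus agree on $\mathcal P_m$, and Lemma \ref{lem:faltings} shows that $\tr\rho=\tr\rho'$.

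As $\mathbb G$ was arbitrary, we have $\bar x_v(s)\sim_n\bar x_v(s')$ at every degree one place $w$ of $K_m$ outside $S$. If $w$ lies below a place in $\mathcal P_{2m}$, then $Nw\leq(2m)^A\leq m^{2A}$. Theorem \ref{thm:sep} then gives $\bar x_v(s)=\bar x_v(s')$.
\end{proof}

\begin{proposition}\label{prop:conj}
Two Selmer sections which agree at level $m$ for all large $m$ are conjugate.
\end{proposition}

Paragraphs \ref{par:nbhd}--\ref{par:place} contain the proof.

\spar{par:nbhd}
\textbf{Passage to a cover.}
Put $\Delta=\pi_1(X_{\bar k})$, and let $\Delta'\subset\Delta$ be an open characteristic subgroup. Such subgroups are cofinal. By compactness, it suffices to show that some $\Delta$-conjugate of $s'$ is congruent to $s$ modulo $\Delta'$.

Let $X'\to X$ be the geometrically connected cover corresponding to $\Delta's(G_k)$, and let $J'$ be its Jacobian. Then $s$ is a Selmer section of $X'$. Let $G_k$ act through $s'$ on the finite set $\Omega=\pi_1(X)/\Delta's(G_k)$. We must show that this action has a fixed point.

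Choose a finite Galois extension $F/k$, containing $K$, such that $G_F$ acts trivially on $\Omega$. An element $\omega\in\Omega$, represented by $\delta\in\Delta$, gives a section $s_\omega=\delta^{-1}s'\delta$ of $X'_F$. At a finite place $v$ of $F$, the $G_v$-set $\Omega$ is the fibre of $X'$ above $x_v(s')$. So the $s_\omega$ are Selmer, and their local points $y_{\omega,v}$ are exactly the distinct points of this fibre. Let $y_v\in X'(F_v)$ be the local point of $s$; it lies above $x_v(s)$.

The abelianisation of $\Delta'$ is the full Tate module $TJ'=\prod_\ell T_\ell J'$. The cocycle $\sigma\mapsto s_\omega(\sigma)s(\sigma)^{-1}$ defines a class
\[
\xi_\omega\in H^1(F,TJ').
\]
Up to sign, its localisation at $v$ is the Kummer class of $[y_{\omega,v}-y_v]\in J'(F_v)$; see \cite[Chapter 7]{Stix}. The local Kummer map is injective because $J'(F_v)$ is profinite. So the map $\omega\mapsto\xi_\omega$ is injective. It is also $\Gal(F/k)$-equivariant, as one sees by representing $\tau\omega$ by $s'(\tau)\delta s(\tau)^{-1}$.

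It therefore suffices to show that some $\xi_\omega$ is zero, for then $\omega$ is a fixed point. Suppose that none is. For each $\omega$ choose a prime $\ell_\omega$ such that the component $\xi'_\omega\in H^1(F,T_{\ell_\omega}J')$ of $\xi_\omega$ is nonzero. We will find a place at which one of the $\xi'_\omega$ is both zero and nonzero.

\spar{par:sigma}
\textbf{A Galois element.}
Let $\Lambda$ be the set consisting of $2$ and the primes $\ell_\omega$. Let $F_\infty$ be generated over $F$ by the $\ell$-power torsion points of $J'$ for all $\ell\in\Lambda$. Since $J$ is a quotient of $J'$, this field contains every $K_m$.

The group $\Gal(F_\infty/F)$ has an open subgroup which is a product of pro-$\ell$ groups, one for each $\ell\in\Lambda$, each open in the image of $G_F$ in $\GL(T_\ell J')$. By Bogomolov's theorem \cite{Bogomolov}, this image contains an open subgroup of the scalars. So $\Gal(F_\infty/F)$ has a central element which acts on $T_\ell J'$ by a scalar $\lambda\neq1$. It follows that $H^1(F_\infty/F,T_\ell J')$ is killed by $\lambda-1$.

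Consequently, each $\xi'_\omega$ of infinite order restricts to a nonzero homomorphism $G_{F_\infty}\to T_{\ell_\omega}J'$. The target is torsion-free, so the kernel has Haar measure zero. Choose $\sigma\in G_{F_\infty}$ outside these finitely many kernels. Then choose an integer $a$ such that $\xi'_\omega(\sigma)$ is nonzero modulo $\ell_\omega^a$ for every $\xi'_\omega$ of infinite order. Let $L\supset F$ be a finite Galois extension of $k$ through which the Galois actions on the groups $J'[\ell_\omega^a]$, and chosen cocycles for the $\xi'_\omega$ modulo $\ell_\omega^a$, all factor.

\spar{par:place}
\textbf{A place.}
Let $S'\supset S\cup\Lambda$ be a finite set of primes outside which $L$ is unramified and $X'\to X$ extends to a finite \'etale cover of $\cX$. Apply Proposition \ref{prop:cheb} to $S'$, the extension $LK_m/K_m$ and the image of $\sigma$. We obtain a degree one place $w$ of $K_m$, outside $S'$, with
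\[
Nw\leq c_{S'}\bigl([L:\QQ]\,m^{4g^2}\bigr)^{64}.
\]
For large $m$ this is at most $m^A$, so $w\in\mathcal P_m$. Choose a place of $LK_m$ above $w$ with Frobenius $\sigma$, and let $v$ be its restriction to $F$. As $\sigma$ fixes $FK_m$, the place $v$ has degree one, and $\sigma|_L$ is a Frobenius element at $v$.

Since $s$ and $s'$ agree at level $m$, the points $x_v(s)$ and $x_v(s')$ have the same reduction. So $y_v$ has the same reduction as $y_{\omega,v}$ for some $\omega$. Put $\ell=\ell_\omega$. The class $[y_{\omega,v}-y_v]$ lies in the kernel of reduction, which is uniquely $\ell$-divisible. Hence $\xi'_\omega$ vanishes at $v$.

Suppose that $\xi'_\omega$ has infinite order. Its vanishing at $v$ gives $\xi'_\omega(\sigma)\in(\sigma-1)J'[\ell^a]=0$ modulo $\ell^a$, contrary to the choice of $\sigma$ and $a$. Suppose instead that $\xi'_\omega$ has finite order. Then it is the image of a nonzero point of $J'(F)[\ell^\infty]$ under the boundary map for $T_\ell J'\to T_\ell J'\otimes\QQ_\ell\to J'[\ell^\infty]$. The corresponding boundary map over $F_v$ is injective, because $J'(F_v)[\ell^\infty]$ is finite. So $\xi'_\omega$ does not vanish at $v$, which is again a contradiction. This proves Proposition \ref{prop:conj} and Theorem \ref{thm:main}.\qed

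\begin{corollary}\label{cor:main}
Let $X$ be a smooth projective geometrically connected curve of genus at least two over a number field $k$.
\begin{enumerate}
\item The finite descent locus $X(\mathbb A_k)_\bullet^{\mathrm{f\text{-}cov}}$ is finite, and so is $X(k)$.
\item The set $\Sec(X/k)$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
By a theorem of Harari and Stix \cite[Theorem 11]{HS}, every point of the finite descent locus is the adelic point of a Selmer section. Its archimedean components range over finite sets of connected components. So the locus is finite by Theorem \ref{thm:main}, and it contains $X(k)$. This proves (1).

By \cite[Theorem 1.1]{OpenAIsec}, every section of a smooth projective geometrically connected curve of genus at least two over a finite extension of $\QQ_p$ comes from a rational point. Hence $\Sec(X/k)=\Sec^\Sel(X/k)$, and (2) follows from Theorem \ref{thm:main}.
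\end{proof}

\end{document}
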